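\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{num}{}[section]
\newcommand{\hh}{\hat h}
\newcommand{\Kb}{\overline K}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbf P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\title{Lehmer's problem for abelian varieties\\ with a supersingular fiber}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For abelian varieties over a global function field with trivial trace and at least one supersingular fiber, we prove the David--Hindry conjecture and its relative form for separable points. The exponent is the optimal one and there is no logarithmic loss. The result covers all powers of non-isotrivial elliptic curves, where it gives a lower bound for regulators that is independent of the base curve.
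\end{abstract}

\section{Introduction}

We will bound the N\'eron--Tate height of a point from below in terms of its degree. Let $K$ be a global function field of characteristic $p$, let $K^s\subseteq\Kb$ be its separable and algebraic closures, and let $A/K$ be an abelian variety of dimension $g$. We fix a symmetric ample line bundle $L$ on $A$ and write $\hh$ for its N\'eron--Tate height. A \emph{torsion subvariety} is a translate of an abelian subvariety of $A_{\Kb}$ by a torsion point. The smallest one containing a point $P$ is denoted by $B(P)$.

The abelian Lehmer conjecture, formulated over number fields by David and Hindry \cite{DH}, predicts
$$\hh(P)\ \ge\ c\,[K(P):K]^{-1/\dim B(P)}$$
for non-torsion points $P$. In its relative form, due to David, the degree is taken over the field generated by the torsion points (see \cite{Ca}). We will take degrees over
$$K^\dagger:=K^{\rm ab}\big(A[N]\ :\ p\nmid N\big),$$
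where $K^{\rm ab}$ is the maximal abelian extension of $K$. Our method needs one special place.

\begin{num}
{\bf Definition.} A place $v$ of $K$ is a \emph{Frobenius place} for $A$ if, over some finite separable extension of $K$, the variety $A$ has good reduction at a place above $v$ and the Frobenius endomorphism of this reduction lifts to an endomorphism of $A$.
\end{num}

\begin{num}\label{examples}
{\bf Fact.} {\it {\rm a)} A place of potentially supersingular reduction is a Frobenius place.

{\rm b)} If $A=E^g$ for a non-isotrivial elliptic curve $E$, then a Frobenius place exists, and $K^\dagger$ contains $K(A_{\rm tors})\cap K^s$.}
\end{num}

\begin{num}\label{main}
{\bf Theorem.} {\it Assume that the $\Kb/\overline\FF_p$-trace of $A$ is zero and that $A$ has a Frobenius place. Then there is a constant $c=c(A/K,L)>0$ with the following property.

Let $\delta\ge1$, and let $V\subseteq A$ be the common zero set of a family of sections of $L^{\delta}$ defined over $K^\dagger$. Then every point $P\in V(K^s)$ with
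$$\hh(P)\le c/\delta$$
lies on a torsion subvariety contained in $V$.}
\end{num}

\begin{num}\label{lehmer}
{\bf Corollary.} (Relative Lehmer bound.) {\it Let $A$ be as in the Theorem.

{\rm a)} There is $c'>0$ such that every non-torsion point $P\in A(K^s)$ satisfies
$$\hh(P)\ \ge\ c'\,[K^\dagger(P):K^\dagger]^{-1/\dim B(P)}.$$

{\rm b)} For every $r\ge1$ there is $c'_r>0$ such that
$$\hh(P_1)\cdots\hh(P_r)\ \ge\ c'_r\,[K^\dagger(P_1,\dots,P_r):K^\dagger]^{-1/g}$$
whenever $(P_1,\dots,P_r)\in A^r(K^s)$ lies on no proper torsion subvariety of $A^r$.}
\end{num}

\begin{num}\label{reg}
{\bf Corollary.} (Regulators.) {\it For every $r\ge1$ there is $c(p,r)>0$ with the following property. Let $\Gamma$ be a smooth projective curve of any genus over an algebraically closed field of characteristic $p$. Let $E$ be an elliptic curve over its function field such that $j:\Gamma\to\PP^1$ is non-constant and separable. Then any $r$ linearly independent rational points of $E$ satisfy
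$$\det\big(\langle P_a,P_b\rangle\big)\ \ge\ c(p,r)\,(\deg j)^{r-1},$$
where the height pairing is normalized by degrees on $\Gamma$.}
\end{num}

\begin{num}
{\bf Remark.} Over number fields, bounds that are optimal up to logarithmic factors were obtained in the CM case by Laurent \cite{Lau} and David--Hindry \cite{DH}, and for the relative problem by Carrizosa \cite{Ca}. A supersingular prime is used for elliptic curves in the recent preprint of Mello \cite{Me}.

Over function fields the known exponents are further from the conjectured one. Put $d=[K(P):K]$. For non-isotrivial elliptic curves one has a bound of order $d^{-2}$, see Hindry--Silverman \cite{HS} and Silverman \cite{Si}. In dimension $g$, Looper \cite{Lo} obtains $d^{-2g-3}(\log d)^{-2g}$ under a hypothesis of bad reduction. These results also apply in characteristic zero and to inseparable points. Theorem \ref{main} says nothing about those cases, nor about abelian varieties without a Frobenius place.
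\end{num}

\begin{num}
{\bf Remark.} Several of our tools are borrowed. Frobenius congruences go back to Dobrowolski \cite{Do}, and the parametrization of a ramified point by a uniformizer is adapted from Amoroso--David \cite{AD}. Congruences coming from inertia are due to Amoroso--Dvornicich \cite{ADv} and Amoroso--Zannier \cite{AZ}; for abelian varieties see Baker--Silverman \cite{BS}. The shape of Theorem \ref{main} and the comparison of Hilbert functions by a determinant are taken from the work of Amoroso--Viada on tori \cite{AV}. The pigeonhole argument on dimensions is that of zero estimates \cite{Ph}.

Two points make a single place sufficient and remove the logarithms. First, the powers of $L$ have bases of sections of uniformly bounded height (section \ref{secdet}). Second, multiplying separable points by a fixed power of $p$ makes the congruences as strong as we wish, and valid in both directions (section \ref{seccong}).
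\end{num}

\begin{num}
{\bf Remark.} a) The exponent $1/g$ for points with $B(P)=A$ is optimal. Dividing $P$ by an integer $N$ prime to $p$ divides the height by $N^2$ and multiplies the degree by at most $N^{2g}$.

b) Separability cannot be dropped when $g\ge2$. Let $E$ be non-isotrivial, $P\in E^g(K)$ with $B(P)=E^g$, and $p^iQ=P$. Factor $[p^i]$ into Frobenius and Verschiebung. One sees that $Q$ is defined over $K_1^{1/p^i}$ for some field $K_1$ with $[K_1:K]\le p^{ig}$. So $Q$ has degree at most $p^{i(g+1)}$, while $\hh(Q)=p^{-2i}\hh(P)$.

c) The condition on the trace cannot be dropped either. Let $A$ be constant and geometrically simple of dimension $g\ge2$ over $K=\FF_q(t)$. The function field of a fixed curve in $A$ is a separable extension of $K$ of arbitrarily large degree $d$. The generic point of the curve then has height $O(1/d)$.
\end{num}

\begin{num}
{\bf Proof of Fact \ref{examples}.} a) On a supersingular abelian variety over a finite field, some power of Frobenius is multiplication by an integer.

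b) The non-constant function $j$ takes a supersingular value. The Galois group acts on $E[p^\infty](\Kb)\cong\mathbb Q_p/\mathbb Z_p$ through an abelian quotient. Hence $\Gal(K^s/K^\dagger)$ fixes all torsion points.\qed
\end{num}

\begin{num}
{\bf Proof of Corollary \ref{lehmer}.} a) Put $k=\dim B(P)$, $d=[K^\dagger(P):K^\dagger]$ and $\nu=k\lceil d^{1/k}\rceil$. As $L^3$ is very ample, the restrictions to $B(P)$ of the sections of $L^{3\nu}$ span a space of dimension at least $\binom{\nu+k}{k}>d$. So some section of $L^{3\nu}$ over $K^\dagger$ vanishes at $P$ but not on $B(P)$. The Theorem gives $\hh(P)>c/(3\nu)\ge c/(6g\,d^{1/k})$.

b) Let $d$ be the degree in question, $h=\min_i\hh(P_i)$, and let $\ell\ne p$ be a fixed prime. Choose powers $N_i$ of $\ell$ with $h\le\hh(P_i)/N_i^2<\ell^2h$, and points $Q_i\in A(K^s)$ with $N_iQ_i=P_i$. Part a) for the point $(Q_1,\dots,Q_r)$ of $A^r$ gives
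$$r\ell^2h\ \ge\ c'(A^r)\,\Big(d\prod_iN_i^{2g}\Big)^{-1/(gr)}.$$
Raise this to the $r$-th power and use $\prod_i\hh(P_i)\ge h^r\prod_iN_i^2$.\qed
\end{num}

\begin{num}
{\bf Proof of Corollary \ref{reg}.} The minimal elliptic surface and its $r$ sections are defined over a finitely generated $\FF_p$-algebra. Specialization to a sufficiently general closed point preserves the degree and the separability of $j$. It also preserves the height pairing, which is given by intersection numbers. So we may assume that the ground field is $\overline\FF_p$.

Put $K=\FF_p(j)$ and fix an elliptic curve $E_0/K$ with invariant $j$. The curves $E$ and $E_0$ become isomorphic over a separable extension of $\overline\FF_p(\Gamma)$ of degree at most $2$. Our lattice thus consists of points of $E_0(K^s)$ defined over one extension of $K^\dagger$ of degree at most $2\deg j$. By Hermite's inequality it has a basis whose product of heights is at most a constant, depending on $r$, times its regulator. Since ${\rm End}(E_{0,\Kb})=\mathbb Z$, Corollary \ref{lehmer}.b) applies to this basis. Finally, heights on $\Gamma$ are $\deg j$ times heights over $K$.\qed
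\end{num}

\section{Galois orbits and their Hilbert functions}

\begin{num}\label{normal}
We now prepare the proof of Theorem \ref{main}. It is enough to prove it after replacing $K$ by a finite separable extension and $L$ by a power. So we may assume the following.

i) The constant field of $K$ is $\FF_q$, and $v$ is a place of degree one at which $A$ has good reduction. An endomorphism $\varphi\in{\rm End}_K(A)$ reduces to the $q$-Frobenius.

ii) The bundle $L$ embeds $A$ into $\PP^n_K$ as an intersection of quadrics, and every section of $L^D$ is given by a form of degree $D$.

iii) $\varphi^*L\cong L^q$. In particular $\hh(\varphi x)=q\,\hh(x)$.

To see iii), note that $\varphi^*L\otimes L^{-q}$ has trivial reduction, so it is algebraically trivial. Being symmetric, it has order at most two, and we replace $L$ by $L^2$.
\end{num}

\begin{num}
{\bf Lemma.} {\it The decomposition group at $v$ is central in $\Gal(K^\dagger/K)$.}

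{\bf Proof.} This property passes to composita, and $K^{\rm ab}$ has it. For $p\nmid N$ the field $K(A[N])$ is unramified at $v$. A Frobenius element acts on $A[N]$ as $\varphi$ does, and $\varphi$ commutes with the Galois action.\qed
\end{num}

\begin{num}
No other property of $K^\dagger$ will be used. Let $K_0\subseteq K^\dagger$ be the fixed field of the inertia group at $v$. Every field between $K_0$ and $K^\dagger$ is Galois over $K$. The extension $K_0/K$ is unramified at $v$, and its Frobenius element $\tau\in\Gal(K_0/K)$ is the same for all places above $v$.

For a field $K_1$ between $K$ and $K^s$ put $G_{K_1}=\Gal(K^s/K_1)={\rm Aut}(\Kb/K_1)$. We write $S_{K_1}(P)$ for the $G_{K_1}$-orbit of $P$, and $B_{K_1}(P)$ for the union of the $G_{K_1}$-conjugates of $B(P)$.
\end{num}

\begin{num}\label{hilb}
{\bf Definition.} Let $X\subseteq\PP^n(\Kb)$ be non-empty. We denote by $H(X;D)$ the codimension of the space of forms of degree $D$ vanishing on $X$, and by $X^{(D)}$ the common zero set of these forms.

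The number $H(X;D)$ is non-decreasing in $X$ and in $D$. The set $X^{(D)}$ grows with $X$ and shrinks as $D$ grows. Both constructions are compatible with the action of $G_K$. If $X\subseteq Y\subseteq X^{(D)}$, then
$$H(Y;\nu)=H(X;\nu)\quad\text{and}\quad Y^{(\nu)}=X^{(\nu)}\qquad\text{for all }\nu\le D.$$
For $X\subseteq A$ and $D\ge2$ one has $X^{(D)}\subseteq A$. Components are always taken over $\Kb$.

The estimates we need for $H$ are independent of the rest of the paper and are proved in section \ref{sectech}. They involve the constant
$$m:=2^{g+1}(g+1)!\ .$$
An integer will be called \emph{admissible} if it is a square, greater than $1$, and prime to $p$.
\end{num}

\section{An estimate for a determinant of sections}\label{secdet}

\begin{num}
For a place $w$ of a finite extension of $K$, let $-\log|\cdot|_w$ extend the normalized valuation of $K$ below $w$. Let $n_w$ be the usual weights in the product formula, so that $\sum_{w|v}n_w=1$.

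Recall N\'eron's canonical metrics (\cite[Chapter 11]{La}, \cite[\S9.5]{BG}). At each place, every line bundle on $A$ has a bounded canonical metric, well defined up to a constant factor. These metrics are compatible with tensor products and with pullback by homomorphisms and translations. We fix the constants for $L$ by a rigidification at the origin. At places of good reduction the metric is then the model metric, and
$$\hh(x)=-\sum_wn_w\log\|\xi\|_w\qquad(0\ne\xi\in L_x).$$
For a non-zero section $\theta$ of $L^D$ over $\Kb$, let $\|\theta\|_w$ be its supremum norm and put $h(\theta)=\sum_wn_w\log\|\theta\|_w$.
\end{num}

\begin{num}\label{basis}
The next statement is a weak form of the semistability of spaces of theta functions, cf.\ \cite{Bo}.

{\bf Lemma.} {\it There is $C\ge0$ such that, for every admissible $D$, the space $H^0(A_{\Kb},L^D)$ is spanned by sections $\theta$ with $h(\theta)\le C$.}

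{\bf Proof.} Write $D=N^2$. As $p\nmid N$, the sheaf $[N]_*\cO_A$ is the direct sum of the line bundles $\alpha\in{\rm Pic}^0(A_{\Kb})[N]$. Hence
$$H^0(L^D)\cong H^0([N]^*L)=\bigoplus_\alpha[N]^*H^0(L\otimes\alpha).$$
Each $L\otimes\alpha$ is a translate of $L$ by a torsion point $T$. So $H^0(L^D)$ is spanned by the sections $\lambda(\psi^*\theta_0)$. Here $\theta_0$ runs through a fixed basis of $H^0(A,L)$, the map $\psi$ is $x\mapsto Nx+T$, and $\lambda:\psi^*L\to L^D$ is an isomorphism.

At a place $w$, the map $\lambda$ multiplies norms by a constant $c_w$. Evaluation at the origin gives $\sum_wn_w\log c_w=\hh(T)-D\hh(0)=0$. Since $\psi$ is surjective, it follows that $h(\lambda(\psi^*\theta_0))=h(\theta_0)$.\qed
\end{num}

\begin{num}\label{local}
Write $K_v=\FF_q((t))$ and $\kappa=\overline\FF_q$. Let $\Omega$ be an algebraic closure of $\kappa((t))$, with the valuation normalized by $\ord t=1$. By an \emph{embedding} we mean a $K$-embedding $\iota:\Kb\to\Omega$. Every place above $v$ comes from one. Let $(\cA,\cL)$ be the abelian scheme over $\FF_q[[t]]$ with rigidified line bundle that extends $(A,L)$.

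Let $K_1\subseteq K^\dagger$ be a finite extension of $K_0$. The compositum of $\kappa((t))$ and $\iota(K_1)$ is a finite Galois extension $\kappa((s))$ of $\kappa((t))$, independent of $\iota$. Its Galois group is identified by $\iota$ with the inertia group $\Gal(K_1/K_0)$. We put $O_1=\kappa[[s]]$, and take $s=t$ if $K_1=K_0$. Finally, put
$$M:=2(C+1).$$
\end{num}

\begin{num}
{\bf Definition.} Let $S,W\subseteq A(K^s)$ be non-empty, with $S$ stable under $G_{K_1}$. We call $W$ \emph{close to $S$ over $K_1$} if the following holds for every embedding $\iota$ and every $D$. Whenever $F\in H^0(\cA_{O_1},\cL^D)$ vanishes on $\iota(S)$, one has $\ord F(\iota y)\ge M$ for all $y\in W$.
\end{num}

\begin{num}\label{det}
{\bf Proposition.} {\it Let $W$ be close to $S$ over $K_1$. If $D$ is admissible and $\hh\le1/D$ on $W$, then}
$$H(W;D)\le2H(S;D).$$

{\bf Proof.} Put $r=H(W;D)$ and $r_0=H(S;D)$. We may assume $r>r_0$. By Lemma \ref{basis} there are points $y_1,\dots,y_r\in W$ and sections $\theta_1,\dots,\theta_r$ of $L^D$ with $h(\theta_a)\le C$ such that
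$$\Delta:=\det\big(\theta_a(y_b)\big)\in\bigotimes_bL^D_{y_b}$$
is not zero. At every place the ultrametric inequality gives $\|\Delta\|_w\le\prod_a\|\theta_a\|_w$.

Now let $w|v$ be given by an embedding $\iota$. The points of $S$ are separable and are permuted by $G_{K_1}$. So the sections vanishing on $S$ form a subspace of codimension $r_0$ which is defined over $K_1$. Consequently the free $O_1$-module $H^0(\cA_{O_1},\cL^D)$ has a basis all but $r_0$ of whose members vanish on $\iota(S)$. This basis is orthonormal for the supremum norm, because the special fiber of $\cA$ is smooth.

Expand the $\theta_a$ in this basis. Then $\Delta$ becomes a linear combination of determinants formed with $r$ distinct basis vectors, with coefficients of absolute value at most $\prod_a\|\theta_a\|_w$. Each of these determinants has at least $r-r_0$ rows in which all entries have order at least $M$. Therefore
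$$\log\|\Delta\|_w\le\sum_a\log\|\theta_a\|_w-M(r-r_0)\qquad(w|v).$$
Summing over all places gives
$$-r\ \le\ -D\sum_b\hh(y_b)\ =\ \sum_wn_w\log\|\Delta\|_w\ \le\ rC-M(r-r_0).$$
This means $r-r_0\le r/2$.\qed
\end{num}

\section{Congruences at the Frobenius place}\label{seccong}

This section provides the sets to which Proposition \ref{det} will be applied. Throughout, $e$ denotes a power of $p$. We recall that multiplication by $e$ factors through the relative Frobenius $\cA\to\cA^{(e)}$, which raises affine coordinates to the $e$-th power. This gives the first statement at once.

\begin{num}\label{amplify}
{\bf Fact.} {\it Let $O$ be a local $\FF_q[[t]]$-algebra and $z$ an element of its maximal ideal. If $a,a'\in\cA(O)$ agree modulo $z$, then $ea$ and $ea'$ agree modulo $z^e$.}\qed
\end{num}

\begin{num}\label{param}
Let $x\in A(\Omega)$ be defined over a separable extension $\kappa((u))$ of $\kappa((s))$, of finite degree $d$. Then $s=\gamma(u)$ for a series $\gamma\in\kappa[[Y]]$ of order $d$. Put
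$$\Lambda=\kappa[[s,Y]],\qquad f=s-\gamma(Y).$$
The specialization $Y\mapsto u$ identifies $\Lambda/f\Lambda$ with $\kappa[[u]]$. Since $\cA$ is smooth and $\Lambda$ is complete, the point $x\in\cA(\kappa[[u]])$ has a \emph{lift} $a\in\cA(\Lambda)$. Values of sections of $\cL^D$ will be computed in local trivializations.
\end{num}

\begin{num}\label{divis}
Separability enters through the following

{\bf Lemma.} {\it Let $a$ be any lift of $x$ and $F\in H^0(\cA_{O_1},\cL^D)$. If $F(ex)=0$, then $F(ea)\in f^e\Lambda$.}

{\bf Proof.} By the factorization through Frobenius, $ea$ is defined over the subring $\Lambda_e=\kappa[[s,Y^e]]$. So $F(ea)$ lies in the kernel of $\Lambda_e\to\kappa[[u]]$. We claim that this kernel is $f^e\Lambda_e$.

The ring $\Lambda_e/(s,f^e)=\kappa[[Y^e]]/(Y^{de})$ has dimension $d$ over $\kappa$. Hence $\Lambda_e/f^e\Lambda_e$ is generated by $d$ elements as an $O_1$-module. Its image $O_1[u^e]$ in $\kappa[[u]]$ is free of rank $d$, because $u^e$ still generates the separable extension $\kappa((u))/\kappa((s))$. So $\Lambda_e/f^e\Lambda_e$ injects into $\kappa[[u]]$.\qed
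\end{num}

\begin{num}\label{frob}
Let $\rho$ be an automorphism of $\Omega$ which extends the map $\sum c_it^i\mapsto\sum c_i^qt^i$ of $\kappa((t))$. It preserves the valuation.

{\bf Proposition.} (Frobenius.) {\it Let $x\in A(\Omega)$ be separable over $\kappa((t))$, let $F\in H^0(\cA_{\kappa[[t]]},\cL^D)$, and suppose that $Q=q^j$ divides $e$. If $F$ vanishes at one of the two points $e\varphi^jx$ and $e\rho^jx$, then its value at the other one has order at least $e/Q$.}

{\bf Proof.} We use \ref{param} with $s=t$. Let $a$ be a lift of $x$. Then $\varphi^ja$ is a lift of $\varphi^jx$. Let $a'$ be the image of $a$ under the automorphism of $\Lambda=\kappa[[t,Y]]$ that raises the coefficients to the $Q$-th power. This is a lift of $\rho^jx$, for the specialization $Y\mapsto\rho^ju$. Let $a''$ be the image of $a'$ under the $\kappa[[t]]$-linear substitution $Y\mapsto Y^Q$.

Modulo $t$, the composite of these two ring homomorphisms is the $Q$-th power map of $\kappa[[Y]]$. Since $\varphi^j$ reduces to the $Q$-Frobenius, we get $\varphi^ja\equiv a''$ modulo $t$. By Fact \ref{amplify}, $e\varphi^ja\equiv ea''$ modulo $t^e$.

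The points $e\varphi^ja$, $ea'$ and $ea''$ have the same closed point, so one trivialization serves for all of them. The series $F_1=F(e\varphi^ja)$ and $F_2=F(ea')$ then satisfy
$$F_1(t,Y)\equiv F_2(t,Y^Q)\pmod{t^e}.$$
By Lemma \ref{divis}, one of $F_1$, $F_2$ lies in the ideal $(t^e,Y^{de})$. Comparing coefficients shows that in either case both lie in $(t^e,Y^{de/Q})$. As $\ord u=\ord\rho^ju=1/d$, the claim follows by specialization.\qed
\end{num}

\begin{num}\label{inertia}
{\bf Proposition.} (Inertia.) {\it Let $x\in A(\Omega)$ be separable over $\kappa((s))$, and let $\sigma$ be an automorphism of $\Omega$ over $\kappa((t))$. If $F\in H^0(\cA_{O_1},\cL^D)$ vanishes at $ex$, then}
$$\ord F(e\,\sigma x)\ \ge\ e\cdot\ord(\sigma s-s).$$

{\bf Proof.} Put $z=s-\sigma s$ and let $a$ be a lift of $x$. The ring $\kappa[[\sigma u]]$ contains $\sigma O_1=O_1$. Consider the two homomorphisms of $\kappa[[t]]$-algebras $\alpha,\beta:\Lambda\to\kappa[[\sigma u]]$ given by
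$$\alpha(s)=s,\qquad\beta(s)=\sigma s,\qquad\alpha(Y)=\beta(Y)=\sigma u.$$
They agree modulo $z$, and $\beta(a)=\sigma x$. By Fact \ref{amplify} we have $F(e\,\sigma x)\equiv F(e\,\alpha(a))$ modulo $z^e$. The map $\alpha$ is $O_1$-linear and $\alpha(f)=z$. So Lemma \ref{divis} shows that $F(e\,\alpha(a))=\alpha(F(ea))$ is divisible by $z^e$.\qed
\end{num}

\begin{num}\label{subgroup}
{\bf Lemma.} {\it If $[K_1:K_0]>m$, there is a subgroup $J\subseteq\Gal(K_1/K_0)$ with $|J|>m$ such that, for every embedding,}
$$\ord(\sigma s-s)\ge\frac1{qm}\qquad(\sigma\in J).$$

{\bf Proof.} Consider the ramification groups $I^i$, in the upper numbering, of the inertia group $I=\Gal(K_1/K_0)$. They are central in $\Gal(K_1/K)$, so they do not depend on the embedding. The decomposition group is abelian. By local class field theory the jumps of the filtration are therefore integers, and $[I^i:I^{i+1}]\le q$ for integers $i\ge0$ \cite[Chapter XV, \S2]{Se}.

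Let $i\ge0$ be the largest integer with $|I^i|>m$, and put $J=I^i$. Then $|J|\le qm$. In the lower numbering $J=I_{\psi(i)}$, where $\psi(i)=\int_0^i[I:I^y]\,dy$. So for $\sigma\in J$ we have
$$\ord(\sigma s-s)\ \ge\ \frac{\psi(i)+1}{|I|}\ \ge\ \frac1{|J|}.$$
The last inequality is clear for $i=0$. For $i\ge1$ it holds because $I^y=J$ for $i-1<y\le i$.\qed
\end{num}

\section{The unramified case}

In this section we work over $K_0$. We show that, up to a constant factor, the orbit of a small point imposes as many conditions on forms as the torsion subvarieties it generates.

\begin{num}\label{unram}
{\bf Proposition.} {\it There are constants $c_1,C_1>0$ such that, for $D$ admissible and $P\in A(K^s)$ with $\hh(P)\le c_1/D$,}
$$H(B_{K_0}(P);D)\le C_1\,H(S_{K_0}(P);D).$$
\end{num}

\begin{num}
Put $r=(g+1)m$. Fix a power $e$ of $p$ with $e\ge q^rM$, and an admissible integer $R\ge\max(2n,q^m)$. We take
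$$c_1=(q^re^2R^{2g+2})^{-1},\qquad D_l=R^{2l}D\quad(0\le l\le g+1).$$
The element $\tau$ acts on the $G_{K_0}$-stable subsets $X$ of $A(\Kb)$, and we put $\Phi X=\tau^{-1}\varphi(X)$. With $S=S_{K_0}(P)$, define
$$S_j=\Phi^j(eS)\quad(0\le j\le r),\qquad W=\bigcup_{j=0}^rS_j.$$
Each $S_j$ is a single $G_{K_0}$-orbit of separable points, of height $q^je^2\hh(P)\le1/D_{g+1}$.
\end{num}

\begin{num}\label{compare}
{\bf Lemma.} {\it For all $j$ and all admissible $\nu\le D_{g+1}$ one has $H(W;\nu)\le2H(S_j;\nu)$.}

{\bf Proof.} Identify $\Kb$ with its image under an arbitrary embedding. Then $\rho$ preserves $\Kb$ and induces $\tau$ on $K_0$. Let $0\le a\le b\le r$ and $i=b-a$. As $x$ runs through $\tau^{-i}\Phi^aS$, the point $e\rho^ix$ runs through $S_a$, and the point $e\varphi^ix$ runs through $S_b$. We have $e/q^i\ge M$. So by Proposition \ref{frob} each of the sets $S_a$, $S_b$ is close to the other over $K_0$. Hence $W$ is close to every $S_j$, and Proposition \ref{det} applies.\qed
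\end{num}

\begin{num}\label{torsion}
{\bf Lemma.} {\it The set $W^{(D)}$ contains a torsion subvariety which meets $W$.}

{\bf Proof.} For $0\le l\le g+1$ put $W_l=\bigcup_{j\le r-lm}S_j$. Let $k_l$ be the largest dimension of a component of $W_l^{(D_l)}$ that meets $W_l$. Then $g\ge k_0\ge\dots\ge k_{g+1}\ge0$. So $k_l=k_{l+1}=:k$ for some $l\le g$.

Choose a $k$-dimensional component $Z$ of $W_{l+1}^{(D_{l+1})}$ which meets $S_a$ for some $a\le r-(l+1)m$. Clearly $Z\subseteq W^{(D)}$. We will show that $Z$ is a torsion subvariety.

Let $Z_0$ be the union of the $G_{K_0}$-conjugates of $Z$, and put $Z_j=\Phi^jZ_0$ for $0\le j\le m$. For $\nu=RD_l$ we have $q^m\nu\le D_{l+1}$. As $\Phi^jW_{l+1}\subseteq W_l$, Lemma \ref{isog}.a) gives
$$S_{a+j}\subseteq Z_j\subseteq W_l^{(\nu)}\subseteq W_l^{(D_l)}.$$
Every component of $Z_j$ has dimension $k=k_l$ and meets $W_l$. It is therefore a component of $W_l^{(D_l)}$. Moreover, Lemma \ref{compare} shows that
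$$H(Z_0\cup\dots\cup Z_m;\nu)\le H(W;\nu)\le2H(S_{a+j};\nu)\le2H(Z_j;\nu)$$
for every $j$. Since $\nu\ge2nD_l$, Corollary \ref{count} implies that two of the $m+1$ sets $Z_j$ have a common component. Thus $\varphi^iZ$ and $\varphi^jZ$ are $G_K$-conjugate for some $i\ne j$.

Let $\mu(Z)$ be the essential minimum of $Z$, i.e.\ the infimum of the numbers $\varepsilon$ such that the points of $Z(\Kb)$ of height at most $\varepsilon$ are Zariski dense. It is finite, as one sees from a finite linear projection onto $\PP^k$. It is Galois invariant and is multiplied by $q$ under $\varphi$. Hence $q^i\mu(Z)=q^j\mu(Z)$, and $\mu(Z)=0$.

The geometric Bogomolov conjecture was proved by Xie and Yuan \cite[Theorem 1.1]{XY}. For an abelian variety with trivial $\Kb/\overline\FF_p$-trace, it states that an irreducible subvariety of essential minimum zero is a torsion subvariety. This applies to $Z$.\qed
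\end{num}

\begin{num}
{\bf Proof of the Proposition.} Let the torsion subvariety of Lemma \ref{torsion} meet $S_a$. Put $f=e\varphi^a$, $b=q^ae^2$ and $B=B_{K_0}(P)$, so that $f^*L\cong L^b$. Since $f$ is an isogeny, $B(fP)=f(B(P))$. So the $G_{K_0}$-stable set $W^{(D)}$ contains $\tau^{-a}f(B)$. Lemmata \ref{isog} and \ref{compare} now give
\begin{align*}
H(B;D)&\le H(B;bD)\le c_fH(f(B);D)\le c_fH(W;D)\\
&\le2c_fH(eS;D)\le2c_fH(S;e^2D).
\end{align*}
There are only $r+1$ possibilities for $f$. By Lemma \ref{double}.a), $H(S;e^2D)$ is at most a constant times $H(S;D)$.\qed
\end{num}

\section{Removing the ramification}

\begin{num}\label{descent}
From now on $e$ is a fixed power of $p$ with $e\ge qmM$.

{\bf Proposition.} {\it There is $c_2>0$ such that, for $D$ admissible and $P\in e\cdot A(K^s)$ with $\hh(P)\le c_2/D$,}
$$H(S_{K_0}(P);D)\le m\,H(S_{K^\dagger}(P);D).$$
\end{num}

\begin{num}
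Fix an admissible integer $R>2^{n+2}$. Note that $R\ge2n$. Put $c_2=R^{-2g-2}$, $D_l=R^{2l}D$ and $S=S_{K^\dagger}(P)$.

The dimension of $S^{(D_l)}$ at $P$ is at most $g$ and is non-increasing in $l$. So there is $l\le g$ such that it takes the same value $k$ for $l$ and for $l+1$. Let $Z$ be a $k$-dimensional component of $S^{(D_{l+1})}$ through $P$, and let $Z_1$ be the union of its $G_{K^\dagger}$-conjugates.

The stabilizer of $Z_1$ in $G_{K_0}$ is open and contains $G_{K^\dagger}$. It equals $G_{K_1}$ for a finite extension $K_1\subseteq K^\dagger$ of $K_0$. With $S_1=S_{K_1}(P)$ we have
\begin{equation}\label{chain}
S\subseteq S_1\subseteq Z_1\subseteq S^{(D_{l+1})}.
\end{equation}
\end{num}

\begin{num}\label{bounded}
{\bf Lemma.} {\it One has $[K_1:K_0]\le m$.}

{\bf Proof.} Suppose not. Take $J$ as in Lemma \ref{subgroup} and put $W=\bigcup_{\sigma\in J}\sigma S_1$. Every point of $S_1$ is $e$ times a separable point. For each embedding, every $\sigma\in J$ extends to an automorphism of $\Omega$ over $\kappa((t))$. So Proposition \ref{inertia} shows that $W$ is close to $S_1$ over $K_1$. By Proposition \ref{det},
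\begin{equation}\label{two}
H(W;\nu)\le2H(S_1;\nu)\qquad\text{for admissible }\nu\le D_{l+1}.
\end{equation}

Now put $\nu=RD_l$. We claim that $Z$ is a component of $W^{(\nu)}$. Let $Y$ be a component of $W^{(\nu)}$ containing $Z$, and let $Y_1$ be the union of its $G_{K_1}$-conjugates. Then $S_1\subseteq Y_1\subseteq W^{(\nu)}$. If $Y$ were not contained in $S_1^{(D_l)}$, no component of $Y_1$ would be. Lemma \ref{double}.b) and (\ref{two}) would then give
$$H(S_1;\nu)\le2^{n+1}R^{-1}H(Y_1;\nu)\le2^{n+2}R^{-1}H(S_1;\nu),$$
contrary to the choice of $R$. So $P\in Y\subseteq S_1^{(D_l)}$, and the last set equals $S^{(D_l)}$ by (\ref{chain}). Hence $\dim Y\le k$, and $Y=Z$ as claimed.

The set $W$ is stable under the inverse image of $J$ in $G_{K_0}$. So every component of every $\sigma Z_1$, $\sigma\in J$, is a component of $W^{(\nu)}$. The sets $\sigma Z_1$ are pairwise distinct by the definition of $K_1$. The components of each of them form one orbit under the normal subgroup $G_{K^\dagger}$, so no two of them have a common component. All of them lie in $W^{(D_{l+1})}$. Thus (\ref{chain}) and (\ref{two}) give, for each $\sigma\in J$,
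$$H\Big(\bigcup_{\sigma'\in J}\sigma'Z_1;D_{l+1}\Big)\le H(W;D_{l+1})\le2H(\sigma Z_1;D_{l+1}).$$
Since $D_{l+1}=R\nu\ge2n\nu$, Corollary \ref{count} yields $|J|\le m$. This is a contradiction.\qed
\end{num}

\begin{num}
{\bf Proof of the Proposition.} By Lemma \ref{bounded}, the orbit $S_{K_0}(P)$ is a union of at most $m$ conjugates of $S_1$. By (\ref{chain}), $H(S_1;D)=H(S;D)$.\qed
\end{num}

\section{Proof of the Theorem}

\begin{num}
Let $P\in V(K^s)$ and assume that $B(P)\not\subseteq V$. We have to show that $\hh(P)>c/\delta$.

Put $S=S_{K^\dagger}(P)$ and $B=B_{K^\dagger}(P)$. The equations of $V$ vanish on $S$, so $S^{(\delta)}\cap A\subseteq V$. As $V$ is stable under $G_{K^\dagger}$, no component of $B$ is contained in $S^{(\delta)}$.

Let $e$ be as in \ref{descent} and $c_3=\min(c_1,c_2)$. Suppose that $D\ge\delta$ is admissible and $\hh(eP)\le c_3/D$. Then
\begin{align*}
H(B;e^2D)&\le c_{[e]}\,H(eB;D)&&\text{by Lemma \ref{isog}.b)}\\
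&\le c_{[e]}\,H(B_{K_0}(eP);D)\\
&\le c_{[e]}C_1\,H(S_{K_0}(eP);D)&&\text{by Proposition \ref{unram}}\\
&\le c_{[e]}C_1m\,H(eS;D)&&\text{by Proposition \ref{descent}}\\
&\le c_{[e]}C_1m\,H(S;e^2D)&&\text{by Lemma \ref{isog}.a)}\\
&\le c_{[e]}C_1m\,2^{n+1}\frac{\delta}{e^2D}\,H(B;e^2D)&&\text{by Lemma \ref{double}.b).}
\end{align*}
It follows that $D\le C_3\delta$, with a constant $C_3\ge1$ independent of $P$, $V$ and $\delta$.

Among the powers of $4$ or of $9$ there is an admissible $D$ with $C_3\delta<D\le9C_3\delta$. For this $D$ the supposition $\hh(eP)\le c_3/D$ must fail. Therefore
$$\hh(P)>\frac{c_3}{9e^2C_3}\cdot\frac1\delta\ ,$$
which proves Theorem \ref{main}.\qed
\end{num}

\section{Lemmata on Hilbert functions}\label{sectech}

\begin{num}\label{double}
{\bf Lemma.} {\it Let $X\subseteq\PP^n(\Kb)$ be non-empty.

{\rm a)} $H(X;2D)\le2^{n+1}H(X;D)$.

{\rm b)} Let $X$ be closed and $\emptyset\ne S\subseteq X$. If no component of $X$ is contained in $S^{(\delta)}$, then for $D\ge\delta$}
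$$H(S;D)\le2^{n+1}\frac\delta D\,H(X;D).$$

{\bf Proof.} a) Fix a monomial order, and call a monomial standard if it is not in the initial ideal of the ideal of $X$. There are $H(X;\nu)$ standard monomials of degree $\nu$, and divisors of standard monomials are standard. Write a standard monomial of degree $2D$ as $\mu_0\mu_1^2$ with $\mu_0$ squarefree. There are at most $2^{n+1}$ choices for $\mu_0$. Given $\mu_0$, the monomial $\mu_1$ is standard of a fixed degree at most $D$.

b) A general form of degree $\delta$ vanishing on $S$ vanishes on no component of $X$. Multiplication by it is injective on the homogeneous coordinate ring of $X$. So
$$H(X;\nu)\ge H(X;\nu-\delta)+H(S;\nu)\qquad(\nu\ge\delta).$$
Add these inequalities for $\nu=2D,\ 2D-\delta,\ \dots$ as long as $\nu\ge D$. This gives $H(X;2D)\ge(D/\delta)H(S;D)$. Now apply a).\qed
\end{num}

\begin{num}\label{isog}
{\bf Lemma.} (Change by an isogeny.) {\it Let $f:A\to A$ be an isogeny with $f^*L\cong L^b$. Let $X\subseteq A(\Kb)$ be non-empty and $D\ge2$.

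{\rm a)} $f(X^{(bD)})\subseteq f(X)^{(D)}$ and $H(f(X);D)\le H(X;bD)$.

{\rm b)} $H(X;bD)\le c_fH(f(X);D)$, where $c_f$ does not depend on $X$ or $D$.}

{\bf Proof.} a) A section of $L^D$ vanishes on $f(X)$ if and only if its pullback vanishes on $X$. By \ref{normal}.ii), this pullback is given by a form of degree $bD$.

b) Since $f$ is finite, $\bigoplus_{\nu\ge0}H^0(L^{b\nu})$ is a finitely generated graded module over $\bigoplus_{\nu\ge0}H^0(L^\nu)$ via $f^*$. Let $c_f$ be the number of elements in a homogeneous system of generators. The multiples of one generator contribute at most $H(f(X);D)$ to $H(X;bD)$.\qed
\end{num}

\begin{num}\label{bounds}
Part b) of the next statement is a weak form of a theorem of Chardin and Philippon \cite{CP}. We include a proof that is valid in every characteristic.

{\bf Lemma.} {\it Let $X\subseteq\PP^n$ be a closed set of pure dimension $k$.

{\rm a)} $H(X;D)\le(k+1)\deg X\cdot D^k$ for $D\ge1$.

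{\rm b)} Suppose that $X$ is a union of components of the zero set $U$ of a family of forms of degree $\delta$. Then, for $D\ge2n\delta$,}
$$H(X;D)\ge\deg X\cdot\frac{(D/2)^k}{k!}.$$

{\bf Proof.} a) We may assume that $X$ is irreducible. Its image under the $D$-th Veronese map has degree $\deg X\cdot D^k$ and spans a projective space of dimension $H(X;D)-1$. The degree of a non-degenerate variety exceeds its codimension. So $H(X;D)\le\deg X\cdot D^k+k$.

b) We show by induction on $k$ that
$$H(X;D)\ge\deg X\cdot\binom{D-n\delta+k}{k}\qquad(D\ge n\delta).$$

Let $k=0$. Choose an affine chart containing $X$, and let $y\in X$. As $y$ is isolated in $U$, there are linear combinations $f_1,\dots,f_n$ of the given equations which form a system of parameters at $y$. Let $O_y$ be the local ring at $y$ of $\Kb[Y_1,\dots,Y_n]/(f_1,\dots,f_n)$. Write
$$f_i(T)-f_i(Y)=\sum_jc_{ij}(T,Y)(T_j-Y_j),\qquad\deg c_{ij}<\delta,$$
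and put $\Delta(T,Y)=\det(c_{ij})$. For $x\in X$, Cramer's rule gives $(x_j-Y_j)\Delta(x,Y)=0$ in $O_y$ for all $j$. If $x\ne y$, some $x_j-Y_j$ is a unit, so $\Delta(x,Y)=0$ in $O_y$. On the other hand, $\Delta(y,Y)$ is the determinant of a matrix expressing the $f_i$ in a regular system of parameters. Such a determinant generates the socle of the complete intersection $O_y$ \cite[\S2.3]{BH}, so it is not zero.

Apply to $\Delta(T,\cdot)$ a linear form on $O_y$ that does not vanish on $\Delta(y,Y)$. We obtain a polynomial in $T$ of degree at most $n\delta$ which vanishes on $X\setminus\{y\}$ but not at $y$. Hence $H(X;D)=\deg X$ for $D\ge n\delta$.

Let $k>0$, and let $\Pi$ be a general hyperplane. The set $X\cap\Pi$ has pure dimension $k-1$ and degree $\deg X$, and it is a union of components of $U\cap\Pi$. As in the proof of Lemma \ref{double}.b),
$$H(X;\nu)\ge H(X;\nu-1)+H(X\cap\Pi;\nu).$$
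Summing over $n\delta\le\nu\le D$ completes the induction.\qed
\end{num}

\begin{num}\label{count}
{\bf Corollary.} {\it Let $U$ be the zero set of a family of forms of degree $\delta$, and let $k\le g$. Let $Z_1,\dots,Z_N$ be non-empty unions of $k$-dimensional components of $U$, no two of which have a common component. Suppose that, for some $D\ge2n\delta$,
$$H(Z_1\cup\dots\cup Z_N;D)\le2H(Z_j;D)\qquad\text{for all }j.$$
Then $N\le m$.}

{\bf Proof.} Choose $Z_j$ of least degree. The two parts of Lemma \ref{bounds} give
$$N\deg Z_j\cdot\frac{(D/2)^k}{k!}\le2(k+1)\deg Z_j\cdot D^k.$$
Hence $N\le2^{k+1}(k+1)!\le m$.\qed
\end{num}

\end{document}
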